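\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\def\dist{\operatorname{dist}}
\def\Id{\operatorname{Id}}
\begin{document}
\title[Smoothness without bunching]
{Smoothness of solutions of cohomology equations over conservative accessible systems and applications to dependence on parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the regularity of solutions of cohomology equations over partially hyperbolic diffeomorphisms. For conservative systems we prove that accessibility alone forces a continuous solution with smooth data to be smooth. No bunching or dynamical coherence is assumed, and the center may have any dimension. It follows that the smooth coboundaries form a closed space and that the solutions are smooth in parameters.

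The precise result is the following. Let $f$ be a $C^\infty$, volume preserving, accessible, partially hyperbolic diffeomorphism of a closed manifold $M$. If $\eta\in C^\infty(M)$ and $\varphi\in C^0(M)$ satisfy
\[
\varphi\circ f-\varphi=\eta,
\]
then $\varphi\in C^\infty(M)$.
\end{abstract}

\subjclass[2020]{37D30, 37A20, 37D25}
\keywords{Cohomology equations, Liv\v{s}ic theory, partial hyperbolicity, accessibility, Pesin theory}
\maketitle

\section{Introduction}

Given a diffeomorphism $f$ of a closed manifold $M$ and a function $\eta\colon M\to\R$, the cohomology equation asks for a function $\varphi$ such that
\begin{equation}\label{cohomology}
\varphi\circ f-\varphi=\eta .
\end{equation}
This is the linear equation behind many questions of rigidity. In the applications one usually obtains a continuous solution first, and then needs to know that it is smooth.

We take $f$ to be partially hyperbolic, with splitting $E^s\oplus E^c\oplus E^u$ and strong foliations $W^s$, $W^u$. Iterating \eqref{cohomology} shows that a continuous solution satisfies
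\begin{equation}\label{leaves}
\varphi(y)-\varphi(x)=\sum_{n\ge0}\bigl(\eta(f^nx)-\eta(f^ny)\bigr),
\qquad y\in W^s(x),
\end{equation}
and a similar formula on unstable leaves. The map $f$ is \emph{accessible} if any two points are joined by a path made of finitely many arcs in these leaves. In that case the two formulas determine $\varphi$ up to a constant. They also show that $\varphi$ is smooth along the leaves when $\eta$ is smooth. The difficulty is that the leaves do not span $TM$ and, in general, vary only H\"older continuously.

For Anosov diffeomorphisms the theory begins with \cite{Livsic71}, and smoothness of the solutions was proved in \cite{LlaveMM86}; see also \cite{Journe88}. Dependence on parameters, with its consequences for diffeomorphism groups, is the subject of \cite{LlaveW11}, which was our starting point. A parameter is a center direction in which nothing moves, and one would like to have regularity in the center also when the dynamics there is arbitrary.

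For partially hyperbolic systems, Katok and Kononenko \cite{KatokK96} obtained smooth solutions under a local form of accessibility when $E^s$ and $E^u$ are $C^\infty$. The most general result that we know of is due to Wilkinson \cite[Theorem~A]{Wilkinson13}. For accessible $f$ and smooth data she shows that a continuous solution is always H\"older, and that it is $C^r$ if $f$ is \emph{strongly $r$-bunched}. This condition compares the $r$-th power of the rates in $E^c$ with the strong rates. It gives $C^\infty$ solutions only when all the center exponents vanish. Even for small perturbations of the time one map of a geodesic flow it gives, in general, only finitely many derivatives, and without bunching it gives none.

Our purpose is to remove the bunching hypothesis for conservative systems. We prove in Theorem~\ref{main} that \emph{if $f$ is $C^\infty$, volume preserving, partially hyperbolic and accessible, then every continuous solution of \eqref{cohomology} with $C^\infty$ data is $C^\infty$}. By \cite{DolgopyatW03} this covers a $C^1$ open and dense set of the smooth conservative partially hyperbolic diffeomorphisms. Accessibility cannot be weakened to ergodicity or to essential accessibility, as an example in \cite{Dolgopyat05} shows. Dependence on parameters is deduced in Theorem~\ref{parameters}.

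A central step is a statement about the foliations alone, Theorem~\ref{nointegrals}. It says that $W^s$ and $W^u$ have no common smooth first integral, even on a set of positive measure.

\subsection{Sketch of the proofs}

We describe the three ideas in the argument, leaving the estimates for the later sections.

\subsubsection{Approximation at a given scale}

It suffices to approximate $\varphi$, for each small $h$, up to any power of $h$ by functions whose derivatives are $h^{-o(1)}$. We first aim for less: that the graph of $\varphi$ is covered, to the same accuracy, by $h^{-o(1)}$ smooth pieces of hypersurface. We call such sets \emph{thin}.

Thinness can be carried along a foliation which is only H\"older. We contract the leaves by the dynamics and replace each piece of hypersurface by the zero set of an auxiliary polynomial, as in \cite{BombieriP89}. A polynomial which is very small on part of a short leaf is small on all of it. The algebraic lemma of Yomdin and Gromov then turns its sublevel set back into smooth pieces. By accessibility it is therefore enough to show that the graph is thin over one set whose measure is not too small. A thin graph may still have corners or vertical tangents, and these are excluded at the end.

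\subsubsection{The directions of zero exponent}

We look for that set in a Pesin block. When no exponent vanishes one can use the version of Journ\'e's lemma in \cite{Llave92}. In general we restrict $\varphi$ to a plaque tangent to the directions of zero exponent. Such plaques, valid for a long but finite time, are used in \cite{BurnsW10} and \cite{DolgopyatKR24}. Small loops of stable and unstable manifolds act smoothly on the plaque and preserve $\varphi$ up to a smooth function. Symmetries of this kind are also the basis of \cite{Wilkinson13}. Either they move in all directions, and $\varphi$ is regular at scale $h$, or they have an approximate first integral.

\subsubsection{First integrals}

An approximate first integral might exist only at a sparse set of scales. We use the dynamics to show that it forces an exact one on a set of positive measure. This step is in the spirit of the dichotomy for templates found in dimension three in \cite{TsujiiZ23} and \cite{EskinPZ23}.

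An exact first integral does not contradict accessibility at once. The paths that provide accessibility may all be atypical, and the integral might behave like the Cantor function. We rule this out by showing that its continuation along paths has a thin graph.

\section{Regularity at a given scale}

Section~\ref{standing} collects the hypotheses and Section~\ref{notation} introduces the asymptotic language used in the rest of the paper. Thin sets are treated in Section~\ref{thinsets}.

\subsection{Standing assumptions}\label{standing}

The manifold $M$ is closed, of dimension $d$, and $m$ is a smooth volume on it. The $C^\infty$ diffeomorphism $f$ preserves $m$, is accessible, and is partially hyperbolic in the pointwise sense of \cite{Wilkinson13}. The function $\eta$ is $C^\infty$ and $\varphi$ is a continuous solution of \eqref{cohomology}. By \cite[Theorem~A, II]{Wilkinson13}, which needs no bunching, $\varphi$ is $\alpha$-H\"older for some $\alpha>0$.

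We write $W^s_r(x)$ for the ball of radius $r$ in the leaf. The following facts, and their analogues for $W^u$, are classical \cite{BrinP74,HirschPS77,PughSW97}. Here $0<\lambda,\theta<1$, and the metric is scaled so that unit balls lie in foliation boxes.
\begin{enumerate}
\item[(F1)] The plaques $W^s_1(x)$ are uniformly $C^\infty$ and $f$ contracts them by the factor $\lambda$. The derivatives of each positive order of $f^n|W^s_1(x)$ are $O(\lambda^n)$.
\item[(F2)] If $d(x,x')\le\delta$ is small and $r\le1$, then $W^s_r(x)$ lies within $\delta^\theta$ of $W^s_{r+1/4}(x')$.
\item[(F3)] In a foliation box, the conditional measures of $m$ have densities bounded above and below with respect to leaf volume.
\end{enumerate}
By \eqref{leaves} and (F1), $\varphi$ is uniformly $C^\infty$ along the leaves.

Let $J^k_x$ be the space of $k$-jets of functions at $x$, and let $f_*P=P\circ f^{-1}$. We fix $L>1/\lambda$, larger than the Lipschitz constants of $f^{\pm1}$. Then $f_*^n$ has norm at most $C_kL^{k|n|}$ on $J^k$.

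There is $\ell$ such that any two points are joined by a path with $\ell$ legs, alternately stable and unstable, of length at most $1/2$. Indeed, by Baire's theorem the points reached from a fixed point by some number of such legs contain an open set, and the successive saturations of this open set cover the compact $M$. A \emph{random path} from $y_0$ is a sequence $y_0,\dots,y_\ell$ in which $y_{j+1}$ is chosen according to normalized leaf volume, alternately in $W^s_1(y_j)$ and $W^u_1(y_j)$.

\begin{lemma}\label{paths}
\textup{(a)} If the law of $y_0$ is at most $m$, then the law of each $y_j$ is at most $Cm$. If moreover $y_0$ lies in an invariant set $X$, then almost surely $y_j\in X$.

\textup{(b)} For every $N$ there is $A$ such that, for small $h$ and every $y_0$, any set of paths from $y_0$ of probability at least $1-h^A$ has $h^N$-dense endpoints.
\end{lemma}

\begin{proof}
Part (a) follows from (F3) and from Hopf's argument, by which invariant sets are saturated mod $0$. For (b), join $y_0$ to a given point by a path $z_0,\dots,z_\ell$ as above. By (F2), if $d(y_j,z_j)\le\delta$, then $d(y_{j+1},z_{j+1})\le2\delta^\theta$ with probability at least $c\delta^d$.
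\end{proof}

\subsection{Notation on regularity}\label{notation}

From now on points, sets and functions may depend on a parameter $h\to0$, and estimates are asserted for all sufficiently small $h$. The data $f,\eta,\varphi$ and constants such as $a,A,C,k,N,\eps$ do not depend on $h$. When a statement concerns many points or functions at once, the bounds are uniform. Equivalently, it holds for every selection of one of them for each $h$.

\begin{defn}
A number is \emph{negligible} if it is $O(h^N)$ for all $N$, \emph{mild} if it is $O(h^{-\eps})$ for all $\eps>0$, and \emph{moderate} if it is $O(h^{-C})$ for some $C$. We write $u\approx v$ if $u-v$ is negligible. An integer is \emph{logarithmic} if it is $O(\log(1/h))$. A \emph{mild ball} is a ball of radius $h^{o(1)}$.

A function or map has \emph{order} $a\ge0$ on a set if, for every $k$, its $C^k$ norm there is at most $h^{-a(k+1)-o(1)}$. It has order $a$ \emph{near} $x$ if this holds on a ball about $x$ of radius $h^{a+o(1)}$. It is \emph{mild} if it has order $0$ and \emph{moderate} if it has some order. It is \emph{flat} at $x$ if its value and each of its derivatives at $x$ are negligible.
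\end{defn}

If an assertion holds for each fixed integer $j$ when $h$ is small, then it holds for some $j=j(h)\to\infty$. We call this \emph{diagonalization}. Because we use it freely, functions depending on $h$ are only required to be $C^{k(h)}$ with $k(h)\to\infty$.

We use three elementary facts.
\begin{enumerate}
\item \emph{Taylor's formula.} A function of order $a$ near $x$ which is flat at $x$ is negligible on $B(x,h^b)$ for every $b>a$.
\item \emph{Interpolation.} If $u$ is moderate and negligible near $x$, then its derivatives are negligible. If $u$ is mild and $|u|\le h^{\beta-o(1)}$ on a mild ball, then $h^{-\beta}u$ is mild.
\item \emph{The Remez inequality} \cite{BrudnyiG73}. If $Y$ has relative measure $\kappa$ in a ball or cube $B$, and $p$ is a polynomial of degree at most $k$, then $\sup_B|p|\le C_k\kappa^{-k}\sup_Y|p|$.
\end{enumerate}

\begin{lemma}\label{smallness}
Given $0<\eps\le1\le C$ there is $\vartheta>0$ such that the following holds for every $N$. If $u$ is mild on a Euclidean ball $B$ of radius $h^\eps$, and $|u|\le h^N$ on a subset $Y$ of measure at least $h^C$, then $|u|\le h^{\vartheta N-1}$ on $B$.
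\end{lemma}

\begin{proof}
Let $r=h^{2C}$ and $j=\lfloor N/2C\rfloor$. There is a ball $B'\subset B$ of radius $r$ in which $Y$ has relative measure at least $cr^{1/2}$. The Taylor polynomial of $u$ of degree less than $j$ at the center of $B'$ is at most $r^jh^{-o(1)}$ on $Y\cap B'$. By the Remez inequality it is at most $r^{j/2}h^{-o(1)}$ on $B'$. Hence its coefficients of degree at most $j/4$ are at most $r^{j/4}h^{-o(1)}$. Taylor's formula of this degree gives $|u|\le h^{\eps j/4-o(1)}$ on $B$. Take $\vartheta=\eps/8C$.
\end{proof}

\begin{lemma}\label{flat}
Let $u$ be negligible on a set $Y$ and have order $a$ near each point of $Y$.

\textup{(a)} If $x\in Y$ and $m(Y\cap B(x,h^b))\ge h^C$ for some $b>a$ and some $C$, then $u$ is flat at $x$.

\textup{(b)} For every $A$, the function $u$ is flat at all points of $Y$ outside a set of measure $h^A$. If $u$ has order $a$ only along the stable (or unstable) leaves, the same holds for flatness along the leaves.
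\end{lemma}

\begin{proof}
For (a), rescale by $h^a$ and apply Lemma~\ref{smallness} and interpolation. For (b), cover $Y$ by $O(h^{-bd})$ balls of diameter $h^b$ and discard those which meet $Y$ in measure less than $h^{A+bd+1}$. For the last assertion do this in each plaque and use (F3).
\end{proof}

Since $A$ is arbitrary, (b) can be applied to a moderate number of functions simultaneously.

\begin{lemma}\label{jets}
Let $n\ge0$ be logarithmic, and let $\gamma$ be a map from a ball into $M$ such that the maps $f^i\circ\gamma$, $0\le i\le n$, are mild. Then every derivative in $w$ of the matrix of $f^n_*$ on $J^k_{\gamma(w)}$, and of its inverse, is at most $L^{kn}h^{-o(1)}$.
\end{lemma}

\begin{proof}
The matrix is a product of $n$ mild factors, and any $i$ consecutive factors have a product of norm at most $C_kL^{ki}$. A derivative of order $l$ is a sum of at most $n^l$ terms, in each of which at most $l$ factors are differentiated.
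\end{proof}

The point of Lemma~\ref{jets} is that the exponential rate does not depend on the order of the derivative.

\subsection{Thin sets}\label{thinsets}

A $C^k$ \emph{chart} is a map $[0,1]^d\to M\times\R$ whose derivatives of orders $1,\dots,k$ are bounded by $1$ in a fixed finite atlas. A map whose derivatives of order $j$ are $O(R^j)$, $R\ge1$, can be cut into $O(R^d)$ charts.

\begin{defn}
A bounded set $Z\subset M\times\R$, depending on $h$, is \emph{thin} if for all $k,N,\eps$ it lies within $h^N$ of the images of at most $h^{-\eps}$ charts of class $C^k$.
\end{defn}

The graph of a bounded mild function is thin, and so is a negligible neighborhood of a thin set. The $h$-neighborhood of a thin set has volume at most $h^{1-o(1)}$.

We use the algebraic lemma of Yomdin and Gromov in the following form \cite{Gromov87,Burguet08}. A semialgebraic subset of a unit cube, of dimension at most $e$, is covered by the images of at most $C$ maps defined on $[0,1]^e$ whose derivatives of orders $1,\dots,k$ are bounded by $1$. The number $C$ depends only on $k$, on the dimensions, and on the number and degrees of the defining polynomials.

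Let $F(x,t)=(fx,t+\eta(x))$. Formula \eqref{leaves} lifts each plaque $W^s_1(x)$ to a uniformly smooth plaque through $(x,t)$, and $F$ maps lifted plaques into lifted plaques. We measure their subsets by projecting to $M$. The same applies to unstable plaques. We will also use the next result with $\eta=0$.

\begin{proposition}\label{saturation}
Let $Z$ be thin and let $A$ be fixed. The union $Z'$ of the lifted stable plaques which meet $Z$ in measure at least $h^A$ is thin. The same is true for unstable plaques.
\end{proposition}

\begin{proof}
Fix $k,N$ and $\eps<1$. In this proof $C$ denotes constants independent of $k,N,\eps$ and of the large integer $J$ chosen below. Let $n$ be the least integer with $\lambda^n\le h^\eps$. The derivatives of order $j$ of $F^{\pm n}$ are $O(h^{-C\eps j})$. Hence $F^nZ$ lies within $h^J$ of $O(h^{-C\eps})$ charts $\gamma$ of class $C^J$. Cut their domains into cubes of side about $h^\eps$, and call the $h^J$-neighborhood of the image of such a cube a piece. There are $O(h^{-C\eps})$ pieces.

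For each piece consider the polynomials $Q$ of degree at most $q$ in $d+1$ local coordinates. The vanishing of the Taylor polynomial of degree $J-1$ of $Q\circ\gamma$ at the center of the cube imposes at most $J^d$ linear conditions. So there is a solution $Q$, with largest coefficient $1$, for some $q=O(J^{d/(d+1)})$. It satisfies $|Q|\le h^{\eps J-1}$ on the piece.

The image under $F^n$ of one of our plaques has radius at most $h^\eps$, and it meets some piece in measure at least $h^{A+C}$. The corresponding $Q$ has bounded derivatives along the lifted leaf. By Lemma~\ref{smallness}, $|Q|\le h^{\vartheta(\eps J-1)-1}$ on the whole image, with $\vartheta$ independent of $J$. Given $N'$, we can take $J$ so large that this is at most $h^{N'q}$, because $J/q\to\infty$.

Every ball of radius $r\le1$ in the coordinate cube contains a point where $|Q|\ge c_qr^q$. Therefore $\{|Q|\le h^{N'q}\}$ lies within $O(h^{N'})$ of the hypersurface $\{|Q|=h^{N'q}\}$, which is covered by $O(1)$ charts of class $C^k$. Apply $F^{-n}$, with $N'$ chosen large in terms of $N$. We find that $Z'$ lies within $h^N$ of $O(h^{-C\eps})$ charts. Since $\eps$ is arbitrary, $Z'$ is thin.
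\end{proof}

\begin{lemma}\label{graphs}
Let $Z$ be thin. There are $O(h^{-10d-1})$ balls $B_i\subset M$ of radius $h^8$, functions $u_i$ of order $8$ on the doubled balls $2B_i$, and a set $R\subset M$ with these properties. The graphs of the $u_i$ form a thin set. The $h^{20}$-neighborhood of $R$ has measure $O(h^2)$. If $(x,t)\in Z$ and $x\notin R$, then $x\in B_i$ and $t\approx u_i(x)$ for some $i$.
\end{lemma}

\begin{proof}
By diagonalization, $Z$ lies within a negligible distance of a mild number of charts of class $C^{k(h)}$. Cut their domains into cubes of side $\delta$, comparable to $h^{10}$. Call a cube bad if it is within $h^3$ of the boundary, or if the projection of the chart to $M$ has Jacobian at most $h^3$ at its center. Let $R$ be the $h^{20}$-neighborhood of the projections of the bad cubes. The cubes of the first kind are a fraction $O(h^3)$ of the total. For a cube of the second kind, the $2h^{20}$-neighborhood of the projection has measure $O(h^3\delta^d)$. This gives the bound on $R$.

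Around the center of any other cube, the projection has an inverse on a ball of radius $ch^6$, with derivatives of order $j$ bounded by $O(h^{-6j})$. This expresses the chart as the graph of a function $u_i$.
\end{proof}

Thinness is unchanged if $h$ is replaced by $h^A$. So we may also make $m(R)\le h^A$, with a moderate number of moderate functions.

\section{First integrals of the strong foliations}

\begin{theorem}\label{nointegrals}
Let $f$ be a $C^\infty$, volume preserving, accessible, partially hyperbolic diffeomorphism, and let $I\in C^\infty(M)$. Then $dI=0$ at almost every point at which $dI$ vanishes on $E^s\oplus E^u$.
\end{theorem}

\begin{proof}
Let $K(I)$ be the set where $dI$ vanishes on $E^s\oplus E^u$. Let $\Gamma_x\subset T^*_xM$ be the smallest measurable field of subspaces which, for every $I\in C^\infty(M)$, contains $dI(x)$ for almost every $x\in K(I)$. It is generated by countably many functions, as one sees by maximizing the integral of the dimension. It is invariant under $f$ and annihilates $E^s\oplus E^u$.

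Suppose that $\dim\Gamma=r\ge1$ on an invariant set $X$ of positive measure. By patching functions on disjoint compact sets we find, for every $\delta>0$, a compact set $K\subset X$ and a smooth map $J\colon M\to\R^r$, both independent of $h$, such that
\begin{equation}\label{spanning}
m(X\setminus K)<\delta,\qquad
dJ^1,\dots,dJ^r\text{ is a basis of $\Gamma$ on }K .
\end{equation}
Let $S$ be one such compact set of positive measure, and let $I$ be the corresponding $J^1$. Consider random paths with $y_0$ distributed according to $m|S$. We prove the following by induction on $j$.

\smallskip
\noindent$(H_j)$ \emph{For every $A\ge1$ there is a moderate number of functions $u$, whose graphs form a thin set, such that for all paths outside a set of measure $O(h^A)$ one of them is moderate near $y_j$ and satisfies}
\begin{equation}\label{induction}
u(y_j)\approx I(y_0),\qquad \dist\bigl(du(y_j),\Gamma_{y_j}\bigr)\approx0 .
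\end{equation}

For $j=0$ take $u=I$. Assume $(H_j)$, and suppose that the next leg is stable; the other case is symmetric.

The differential of $u$ along $W^s$ is negligible at $y_j$. By Lemmas~\ref{flat} and~\ref{paths}(a), after discarding paths of measure $O(h^A)$ it is flat along the leaf at $y_j$. Hence $u\approx I(y_0)$ on a stable ball of radius $h^C$ about $y_j$. Apply Proposition~\ref{saturation}, with $\eta=0$, to a negligible neighborhood of the graphs. It shows that the points $(y_{j+1},I(y_0))$ of the remaining paths form a thin set. Lemma~\ref{graphs} then provides functions $u'$ satisfying the first half of \eqref{induction} at $y_{j+1}$.

It remains to prove the second half. Let $p_h=du'(y_{j+1})$, a function of the path defined outside a set of measure $O(h^A)$. The functions $u'$ obtained at the scales $h$ and $h/2$ agree at $y_{j+1}$ up to a negligible error. By Lemma~\ref{flat} applied to their differences, $p_h\approx p_{h/2}$ outside a set of measure $O(h^A)$. Summing over the scales $2^{-i}h$, we get
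\[
\sup_i|p_h-p_{2^{-i}h}|\approx0
\]
outside a set of measure $O(h^A)$. So it is enough to prove the qualitative statement that $\dist(p_h,\Gamma_{y_{j+1}})\to0$ in measure.

Fix $\delta$, and $K,J$ as in \eqref{spanning}. Let $n$ be the least integer with $\lambda^n\le h$, and put $J_n=J\circ f^n$. Since $m$ is invariant, both $f^ny_j$ and $f^ny_{j+1}$ are in $K$ outside a set of paths of measure $O(\delta)$. Then $dJ_n$ spans $\Gamma$ at $y_j$ and at $y_{j+1}$, and has a moderate right inverse at these points. Almost every point of $K$ is a density point of $K$ in its stable leaf, and at such a point $J$ is constant to infinite order along the leaf. Hence $J_n(y_j)\approx J_n(y_{j+1})$.

The form $du\wedge dJ_n^1\wedge\dots\wedge dJ_n^r$ is negligible at $y_j$. By Lemma~\ref{flat} it is flat there, outside a set of measure $O(h)$. Completing $J_n$ to a moderate system of coordinates, we get $u\approx\Theta\circ J_n$ on a ball of radius $h^C$ about $y_j$, where $\Theta$ is moderate near $J_n(y_j)$. A moderate number of functions $\Theta$ serves all these points, as one sees by taking a sufficiently fine net among them. Now
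\[
\Theta\bigl(J_n(y_{j+1})\bigr)\approx u(y_j)\approx I(y_0)\approx u'(y_{j+1}).
\]
One more application of Lemma~\ref{flat} gives $p_h\approx d(\Theta\circ J_n)(y_{j+1})$, outside a further set of measure $O(h)$. This covector lies in $\Gamma_{y_{j+1}}$. As $\delta$ is arbitrary, $(H_{j+1})$ follows.

Finally take $j=\ell$ and $A$ large. By Fubini's theorem and Lemma~\ref{paths}(b), there is $S'\subset S$ with $m(S')\ge m(S)/2$ such that $M\times I(S')$ lies in the $2h$-neighborhood of a thin set. The volume of this neighborhood tends to $0$. But $dI\ne0$ on the compact set $S$, so the measure of $I(S')$ is bounded below. This contradiction shows that $\Gamma=0$.
\end{proof}

\section{The cohomology equation on a Pesin block}

This section is devoted to the following local statement.

\begin{theorem}\label{local}
There is a set $S\subset M$, depending on $h$, with $m(S)\ge h$, such that the graph of $\varphi|S$ is thin.
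\end{theorem}

Section~\ref{plaques} contains what we need from Pesin theory. In Section~\ref{neutral} we turn Theorem~\ref{nointegrals} into a statement at scale $h$, and in Section~\ref{journe} we prove a form of Journ\'e's lemma. The proof is completed in Section~\ref{center}.

\subsection{Plaques}\label{plaques}

Let $E^-,E^0,E^+$ be the sums of the Oseledets spaces with negative, zero and positive exponents, and let $W^-,W^+$ be the Pesin stable and unstable manifolds; see \cite{BarreiraP07}. Fix an invariant set $X$ of positive measure on which these spaces have constant dimensions and the nonzero exponents exceed some $2\chi>0$ in modulus. Put $d_0=\dim E^0$. We do not assume that $m$ is ergodic.

Countably many measurable functions, finite almost everywhere, occur below: the inverse sizes of Pesin charts, the constants in the Oseledets theorem for jets, and so on. A \emph{block} is a compact subset of $X$ of positive measure, independent of $h$, on which each of them is bounded. Blocks exhaust $X$ mod $0$. Given a block $\Lambda$, we call a point \emph{regular} if it lies in $f^n\Lambda$ with $n$ logarithmic.

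A block $\Lambda$ is \emph{thick} if, for some $c>0$,
\begin{equation}\label{thick}
m\bigl(f^n\Lambda\cap B(y,\rho)\bigr)\ge\frac{c\,\rho^d}{(1+n^2)\log^2\rho}
\qquad (n\in\mathbb Z,\ y\in f^n\Lambda,\ \rho<1/2).
\end{equation}
Every block contains a thick one. To see this, fix for each $i\ge1$ a cover of $M$ by open balls $B$ of radius $2^{-i}$, with bounded overlap. Run through all the pairs $(B,n)$, each infinitely often. Delete $f^{-n}B$ whenever the current set meets it in measure less than $c'm(B)/((1+n^2)i^2)$. The total measure deleted is $O(c')$, and the limit set satisfies \eqref{thick}.

\begin{proposition}\label{pesin}
Let $\Lambda$ be a block. At regular points $y$ the angles of the splitting $E^-\oplus E^0\oplus E^+$ are at least $h^{o(1)}$. There are discs $V^\pm(y)$, tangent at $y$ to $E^0\oplus E^\pm$, and retractions $\pi^\pm_y$ of $V^\pm(y)$ onto $V^0(y)=V^+(y)\cap V^-(y)$, with $\ker D\pi_y^\pm(y)=E^\pm(y)$. They are all mild near $y$. After decreasing $\theta$, they have the following properties on suitable mild balls, together with the symmetric ones for $f^{-1}$.

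\textup{(a)} For logarithmic $n\ge0$, the map $f^n|V^-(y)$ is mild, takes values in $V^-(f^ny)$, and commutes with the retractions.

\textup{(b)} On $V^-(y)$, the function $\varphi-\varphi\circ\pi^-_y$ is within a negligible distance of a mild function.

\textup{(c)} If $y,y'$ are regular and $d(y,y')\le2\rho$, where $\rho=h^a$ and $a>0$, then their discs and retractions are $\rho^\theta$-close, together with their derivatives.

\textup{(d)} For almost every $x\in\Lambda$ the following holds. Let $Y$ have full leaf measure in $\Lambda\cap W^+_{\rm loc}(x)$. The points of $B(x,2h)$ within a negligible distance of some $V^-(y)$, with $y\in Y$ and $d(x,y)=O(h)$, have relative measure tending to $1$.
\end{proposition}

\begin{proof}
For each $\eps=1/i$ take Lyapunov charts whose distortion changes along orbits by at most $e^{\eps}$ at each step. Rescale them so that, on the unit ball, $f^{\pm1}$ is $\eps$-close to its linear part in $C^{i}$, and extend these maps to $\R^d$ by a cutoff. The linear parts contract $E^-$ and expand $E^+$ at a rate greater than $\chi$, and they distort $E^0$ by $e^{O(\eps)}$.

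Given $k$, when $\eps$ is small the invariant manifold and $C^r$ section theorems \cite{HirschPS77} apply to this sequence of maps. They give center-stable and center-unstable manifolds $V^-$, $V^+$, and their fibrations $\pi^\mp$ over $V^0$ by stable and unstable manifolds. All of these have $C^k$ bounds depending only on $k$. The $n$-th iterate restricted to $V^-$ has $C^k$ norm $O(e^{Ck\eps n})$ and contracts the fibers by $e^{-\chi n}$.

Now let $\eps=\eps(h)\to0$ so slowly that the distortion of the charts at points of $\Lambda$ is mild. Put $T=\lceil\eps^{-1/2}\log(1/h)\rceil$. Then $e^{\eps T}$ is mild, $e^{-\chi T}$ is negligible, and $T$ exceeds every logarithmic integer. The points of $V^-(y)$ in a suitable mild ball follow true orbits of $f$ up to time $T$. This proves the first assertions and (a). Part (b) follows from the H\"older continuity of $\varphi$, since
\[
\varphi(z)-\varphi(\pi^-_yz)\approx\sum_{0\le n<T}\bigl(\eta(f^n\pi^-_yz)-\eta(f^nz)\bigr).
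\]

For (c), let $n=\lfloor\log(1/\rho)/(2\log L)\rfloor$. The orbits of $y$ and $y'$ stay $2\rho^{1/2}$-close between the times $-n$ and $n$. So the orbit of a point $z\in V^-(y')$ in a small enough mild ball stays in the charts of $y$ up to time $n$. The distance to $V^-$ is expanded, hence $z$ is within $\delta=e^{-\chi n/2}$ of $V^-(y)$. The same argument applies to $V^+$ and $V^0$. Take $\bar z\in V^-(y)$ and $\bar z'\in V^0(y)$ within $\delta$ of $z$ and of $\pi^-_{y'}z$. At time $n'=\lfloor\log(1/\delta)/(2\log L)\rfloor$ their images are within $e^{-\chi n'/2}+2\delta^{1/2}$ of each other. Projecting to $V^0$ and returning by (a), we see that $\pi^-_y\bar z$ is within a fixed power of $\rho$ of $\bar z'$. Interpolation takes care of the derivatives.

Part (d) is a form of the absolute continuity in \cite{DolgopyatKR24}; we give the argument. Almost every $x\in\Lambda$ is a density point of $\Lambda$ in $W^+(x)$. Let $D_0$ be the ball of radius $Ch$ about $x$ in this leaf, with $C$ large. Let $D$ be a plane parallel to $E^+(x)$, in exponential coordinates, which meets $B(x,2h)$. Fix $A$ and let $n=\lceil A\log(1/h)\rceil$.

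For $y\in Y\cap D_0$, the orbit of $y_D=V^-(y)\cap D$ stays within $h^{1-o(1)}$ of the orbit of $y$ up to time $n$. By the graph transform, the iterates of $W^+(x)$ and $D$ contain mild graphs in the unstable cone around these two orbits. Suppose $w\in D_0$ and $f^nw$ is within leaf distance $h^{1/2}$ of $f^ny$. Define $\Pi(w)\in D$ by letting $f^n\Pi(w)$ be the point where the normal to the first graph at $f^nw$ meets the second graph.

The orbits of $w$ and $\Pi(w)$ stay $h^{1/3}$-close up to time $n$. By expansion along the graphs, this property determines each of the two points from the other, once they lie on a common normal at time $n$. So $\Pi$ is well defined and injective. The tangent planes to the two graphs are $O(h)$-close at time $0$, and the dynamics contracts their difference, so they are $h^{1/4}$-close along these orbits. Hence $\Pi$ has Jacobian $1+o(1)$. Also $d(\Pi(w),y_D)\le e^{-\chi n}$, and for large $A$ the map $\Pi$ changes the $E^+(x)$ coordinate by $o(h)$. Thus the $h^{\chi A}$-neighborhood of the discs $V^-(y)$ covers $D\cap B(x,2h)$ up to measure $o(h^{\dim D})$. Integrate over $D$ and diagonalize in $A$.
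\end{proof}

\subsection{Neutral functions}\label{neutral}

Let $\cT^k_x\subset J^k_x$ be the Oseledets space of exponent zero for the cocycle $f_*$. Truncation maps $\cT^{k+1}_x$ onto $\cT^k_x$. We write $\cT_x$ for the space of formal series at $x$ all of whose jets lie in these spaces. The differential of such a series vanishes on $E^-\oplus E^+$, which contains $E^s\oplus E^u$.

We say that a function $P$ is \emph{neutral} at $y$ if $\dist(j^k_yP,\cT^k_y)\approx0$ for every $k$. On a block, $f^n_*$ has norm $e^{o(|n|)}$ on $\cT^k_y$, and for some $\chi_k>0$
\[
\dist(p,\cT^k_y)\le C_ke^{-\chi_kn}\bigl(|f^n_*p|+|f^{-n}_*p|\bigr),
\qquad p\in J^k_y,\ n\ge0 .
\]
Consequently $P$ is neutral at a point $y$ of a block as soon as there are constants $a_k$ such that
\begin{equation}\label{criterion}
|f^n_*j^k_yP|\le h^{-a_k}\quad\text{for every $k$ and every logarithmic $n$}.
\end{equation}

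\begin{proposition}\label{noneutral}
There are thick blocks $\Lambda'\subset\Lambda$ with the following property. If $x\in\Lambda'$, and $P$ is moderate near $x$ and neutral on $\Lambda\cap B(x,h^C)$ for some $C$, then $dP(x)\approx0$.
\end{proposition}

For the proof we compare $P$ with the solutions of a linear system which does not depend on $h$. The system is built from the next lemma, which is the usual convergence argument for normal forms; compare \cite{Tsujii26}.

\begin{lemma}\label{continuation}
For every $k$ there is $K$ such that, for almost every $x\in X$, there is a linear map $p\mapsto\tau^k_p$ from $\cT^K_x$ to the smooth sections of $J^k$ over $W^+(x)$, with these properties. It commutes with $f_*$ and with truncation. If $P$ is a smooth function whose Taylor series at $x$ is in $\cT_x$, and $p=j^K_xP$, then $\tau^k_p-j^kP$ vanishes to infinite order at $x$ along $W^+(x)$. The same holds for $W^-$.
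\end{lemma}

\begin{proof}
Choose $D_0$ with $\chi D_0>k\log L$ and put $K=k+D_0$. Choose $P$ as in the statement with $j^K_xP=p$. For $D\ge D_0$ let $\sigma_n$ be the Taylor polynomial of degree $D$, at $f^{-n}x$, of the section $j^k(P\circ f^n)$ along $W^+(f^{-n}x)$. Its coefficients are at most $e^{o(n)}$. The difference $f_*\sigma_{n+1}-\sigma_n$ has zero $D$-jet at $f^{-n}x$.

A compact piece of $W^+(x)$ is mapped by $f^{-n}$ into a ball of radius $O(e^{-\chi n})$. By Lemma~\ref{jets} for $f^{-1}$, with $h=e^{-n}$, the $C^l$ norm of $f_*^{n+1}\sigma_{n+1}-f_*^n\sigma_n$ on that piece is at most $L^{kn}e^{-\chi(D+1-l)n+o(n)}$. So $f_*^n\sigma_n$ converges in $C^{D-D_0}$. The same estimate shows that the limit $\tau_p^k$ does not depend on $D$. Taking $D=D_0$ we see that it depends only on $p$. Taking $D$ large we see that it is smooth and has the required Taylor series.
\end{proof}

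By \cite{LedrappierS82,LedrappierY85} there is a measurable partition $\xi^+$ of $X$ whose atoms $\xi^+(x)$ are relatively compact neighborhoods of $x$ in $W^+(x)$, such that the partitions $\xi^+_n=f^{-n}\xi^+$ increase to the partition into points. Its conditional measures $m^+_x$ are equivalent to leaf volume. Define
\[
\cM^{+,k}_x=\bigl\{p\in\cT^K_x:\ \tau^k_p(y)\in\cT^k_y\text{ for $m_x^+$-almost every }y\bigr\}.
\]
Since $f\xi^+(x)\supset\xi^+(fx)$, we have $f_*\cM^{+,k}_x\subset\cM^{+,k}_{fx}$. By recurrence the dimension is constant along almost every orbit, so equality holds. Define $\xi^-_n$ and $\cM^{-,k}_x$ in the same way for $f^{-1}$.

Let $\cN^k_x$ consist of the series in $\cT_x$ whose $K$-jet lies in $\cM^{+,k}_x\cap\cM^{-,k}_x$. Put
\[
\cN_x=\bigcap_k\cN^k_x,\qquad \Delta_x=\{dP(x):P\in\cN_x\}.
\]
A system of linear equations, each involving finitely many unknowns, is solvable if its finite subsystems are. Hence $\Delta_x=\{dP(x):P\in\cN^k_x\}$ for all $k$ larger than some $k(x)$.

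\begin{lemma}\label{nearexact}
For each block $\Lambda$ there is $\delta>0$ such that the following holds. Let $x\in\Lambda$ and let $P$ be moderate near $x$. Suppose that $P$ is neutral at $x$, and on a set which, for some $C$, has conditional measure greater than $1-\delta$ in all the atoms $\xi^\pm_n(x)$ with $n\ge C\log(1/h)$. Then $\dist(dP(x),\Delta_x)\approx0$.
\end{lemma}

\begin{proof}
Fix $k$ larger than $k(x)$ on $\Lambda$, and omit it from the notation for $\cM^\pm$. By compactness of the unit sphere of $\cT^K_z/\cM^+_z$, for almost every $z$ there is $\delta>0$ such that
\begin{equation}\label{determining}
m^+_z\bigl\{y:\ \dist(\tau^k_p(y),\cT^k_y)\ge\delta\dist(p,\cM^+_z)\bigr\}\ge\delta
\quad\text{for all }p\in\cT^K_z .
\end{equation}
We may also require that $f^{-n}\xi^+(z)$ has diameter at most $\delta^{-1}e^{-\chi n}$ for all $n\ge0$. Let $X_\delta$ be the set of such $z$. By the ergodic theorem, almost every orbit visits some $X_\delta$ during each time interval $[n,2n]$ with $n$ large. On a block, $\delta$ and the threshold for $n$ are uniform. In particular the atoms $\xi_n^+(x)$ shrink at a uniform exponential rate.

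Let $p\in\cT^K_x$ be the jet nearest to $j^K_xP$. Since $P$ is neutral at $x$, Lemma~\ref{continuation} shows that the moderate section $\tau^k_p-j^kP$ is flat at $x$ along $W^+(x)$. Choose a logarithmic $n\ge C\log(1/h)$, with $f^nx\in X_\delta$, so large that this section is negligible on $\xi^+_n(x)$. Then $\dist(\tau^k_p(y),\cT^k_y)\approx0$ on a subset of this atom of conditional measure greater than $1-\delta$.

Apply $f^n$, which distorts jets moderately, and use \eqref{determining} at $z=f^nx$. This gives $\dist(f_*^np,\cM^+_z)\approx0$, hence $\dist(p,\cM^+_x)\approx0$. In the same way $\dist(p,\cM^-_x)\approx0$. On a block, the distance to $\cM^+_x\cap\cM^-_x$ is at most a constant times the sum of these two distances.
\end{proof}

We also need the formal Frobenius theorem. Suppose that the vector fields $Y_i=\partial_i+\sum_{j>q}a_{ij}\partial_j$, $1\le i\le q$, have brackets vanishing to infinite order at $x$. Let $\varpi_x$ be the local retraction onto $\{y:\ y_i=x_i,\ i\le q\}$ obtained by following their flows one after another. Then each $Y_i\varpi_x$ vanishes to infinite order at $x$. If the fields are mild and their brackets are flat at $x$, then $\varpi_x$ is mild and each $Y_i\varpi_x$ is flat at $x$.

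\begin{lemma}\label{exact}
$\Delta_x=0$ for almost every $x\in X$.
\end{lemma}

\begin{proof}
Suppose that $\dim\Delta=r\ge1$ on a block $\Lambda$. We will construct a function which contradicts Theorem~\ref{nointegrals}.

\emph{Step 1.} Let $x$ be a typical point of $\Lambda$, and let $P$ be a smooth function whose Taylor series at $x$ is in $\cN_x$. Neither depends on $h$. We show that $P$ is neutral on a set $S\subset\Lambda\cap B(x,2h)$ whose relative measure in the ball tends to $1$.

For almost every $y\in\Lambda\cap W^+_{\rm loc}(x)$ at distance $O(h)$ from $x$, the function $P$ is neutral at $y$, by Lemma~\ref{continuation} and the definition of $\cN_x$. So for logarithmic $n\ge0$ the jets of $P\circ f^{-n}$ at $f^ny$ are mild. Let $Q$ be a mild function with these jets. The section $j^k(P-Q\circ f^n)$, restricted to $V^-(y)$, is flat at $y$. By Lemma~\ref{jets} and Proposition~\ref{pesin}(a), it is $L^{kn}$ times a mild section. Hence it is negligible at the points $z\in V^-(y)$ at distance $O(h)$ from $y$.

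It follows that $f^n_*j^k_zP$ is mild for these $z$, and for all points at negligible distance from them. The same argument applies to $n\le0$ and $V^+$. Now Proposition~\ref{pesin}(d) and \eqref{criterion} give the claim.

\emph{Step 2.} By the maximal inequality for martingales, the points $x'$ for which $B(x,2h)\setminus S$ has conditional measure at least $\delta$ in some atom $\xi^\pm_n(x')$ form a set of measure $o(h^d)$. So Lemma~\ref{nearexact} gives $\dist(dP(x'),\Delta_{x'})\approx0$ for all $x'\in B(x,h)$ outside a set of measure $o(h^d)$.

Apply this to $r$ functions $P^1,\dots,P^r$ whose differentials span $\Delta_x$. We find that, at almost every $x\in\Lambda$, the field $\Delta$ has an approximate Taylor expansion of every order, namely that of the integrable field spanned by the $dP^i$. A measurable map with approximate Taylor expansions of order $k$ almost everywhere agrees with a $C^k$ map outside a set of arbitrarily small measure \cite{LiuT94}. We use this for every $k$, restrict to density points, and apply Whitney's extension theorem. We obtain a $C^\infty$ field which agrees with $\Delta$ on a compact set $K$ of positive measure, and whose Frobenius tensor vanishes to infinite order on $K$. In suitable coordinates its kernel is spanned by fields $Y_1,\dots,Y_{d-r}$ as above.

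\emph{Step 3.} Take nested partitions into dyadic cubes of sides $\rho_j=\rho_0^{2^j}$, starting from a small cube $Q_0$ which is at least half filled by $K$. In each cube $Q$ which meets $K$ choose $x_Q\in K$. If $Q$ is of generation $j$ and $Q'$ is its parent, define on $B(x_Q,\rho_j^{1/2})$
\[
I_Q=I_{Q'}\circ\varpi_{x_Q},\qquad\text{starting from }I_{Q_0}=y_d\circ\varpi_{x_{Q_0}} .
\]
Then $\|I_Q\|_{C^k}\le C_k^{j+1}$, which is mild in $\rho_j$, and $Y_iI_Q=O(\rho_j^N)$ for every $N$. Since $I_{Q'}$ is almost constant along the flows of the $Y_i$, the difference $I_Q-I_{Q'}$ is also $O(\rho_j^N)$ for every $N$, and so are its derivatives.

Let $\omega_Q$ be a cutoff supported in $Q$ and equal to $1$ outside the $\rho_j^2$-neighborhood of $\partial Q$. The series
\[
I=I_{Q_0}+\sum_{Q\ne Q_0}\omega_Q\,(I_Q-I_{Q'})
\]
converges in $C^\infty(Q_0)$. If $\rho_0$ is small, then $dI\ne0$, and a subset of $K\cap Q_0$ of positive measure avoids all the boundary layers. On this subset $dI=\lim dI_Q$ annihilates the $Y_i$. So it lies in $\Delta$ and vanishes on $E^s\oplus E^u$. This contradicts Theorem~\ref{nointegrals}.
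\end{proof}

\begin{proof}[Proof of Proposition~\ref{noneutral}]
Let $\Lambda$ be a thick block on which $\Delta=0$. By the martingale theorem, the conditional measure of $\Lambda$ in $\xi^\pm_n(x)$ tends to $1$ for almost every $x\in\Lambda$. Let $\Lambda'\subset\Lambda$ be a thick block on which this convergence is uniform, and apply Lemma~\ref{nearexact}.
\end{proof}

\subsection{Journ\'e's lemma at one scale}\label{journe}

From now on $\Lambda'\subset\Lambda$ are the blocks of Proposition~\ref{noneutral}. The next lemma is a variant of the results in \cite{Journe88,Llave92,Wilkinson13}.

\begin{lemma}\label{gluing}
Let $\rho=h^a$ with $a>0$, let $n$ be logarithmic, let $x\in f^n\Lambda$, and put $Y=f^n\Lambda\cap B(x,\rho)$. Suppose that for $y\in Y$ we are given mild functions $\psi^\pm_y$ on $V^\pm(y)$, with
\[
\psi^-_y\approx\psi^+_{y'}\quad\text{on }V^-(y)\cap V^+(y')\cap B(x,\rho^{1/2})
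\qquad(y,y'\in Y).
\]
Then there is a function $P$ of order $a$ on $B(x,\rho)$ such that $P\approx\psi^\pm_y$ on $V^\pm(y)\cap B(x,\rho)$ for all $y\in Y$.
\end{lemma}

\begin{proof}
Take linear coordinates $(s,c,u)$ adapted to $E^-\oplus E^0\oplus E^+$ at $x$. Rescale them by $\rho h^{-o(1)}$, so that $B(x,\rho)\subset[-1,1]^d$, and work in $[-2,2]^d$. By Proposition~\ref{pesin}(c), for some $\sigma>0$ the discs $V^-(y)$ and $V^+(y)$ are graphs
\[
u=u(y)+O(h^\sigma),\qquad s=s(y)+O(h^\sigma).
\]
The derivatives of order $j\ge1$ of these graphs and of the $\psi^\pm_y$ are at most $\rho^{j-1}h^{-o(1)}$. By \eqref{thick}, the sets $s(Y)$ and $u(Y)$ have measure at least $h^{o(1)}$.

Fix $N$. Suppose that $P$ is a polynomial of bounded degree with mild coefficients, and that $|\psi^\pm_y-P|\le e$ on all the discs, where $e\ge h^N$ is mild. We start with $P=0$, and we show how to replace $e$ by $eh^{\sigma/2}$.

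By Taylor's formula, $\psi^-_y-P$ and $\psi^+_y-P$ are within $h^{N+\sigma}$ of polynomials $p_y(s,c)$ and $q_y(c,u)$ of some bounded degree $D$. These polynomials and their derivatives are $O(e)$. The hypothesis gives, for all $c$,
\begin{equation}\label{grid}
|p_y(s(y'),c)-q_{y'}(c,u(y))|=O(eh^\sigma)\qquad(y,y'\in Y).
\end{equation}
Choose $y_i\in Y$ which maximize the Vandermonde determinant of degree $D$ at the points $u(y_i)$. The Lagrange polynomials $l_i(u)$ are bounded by $1$ on $u(Y)$, so they are mild by the Remez inequality. Put
\[
Q(s,c,u)=\sum_i l_i(u)\,p_{y_i}(s,c).
\]
By \eqref{grid}, $|Q(s(y'),c,u)-q_{y'}(c,u)|\le eh^{\sigma-o(1)}$ for all $y'\in Y$. Using \eqref{grid} again, the same bound holds for $Q(s,c,u(y))-p_y(s,c)$ when $s\in s(Y)$. By the Remez inequality it holds for all $s$. Passing from the planes $u=u(y)$ and $s=s(y)$ to the discs changes $Q$ by at most $eh^{\sigma-o(1)}$. So the errors of $P+Q$ are at most $eh^{\sigma/2}$.

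After a bounded number of steps the errors are below $h^N$. Diagonalize in $N$.
\end{proof}

\subsection{The directions of zero exponent}\label{center}

A local diffeomorphism $\kappa$ between mild balls of two discs $V^0$ is \emph{admissible} if $\kappa^{\pm1}$ are mild and $\varphi\circ\kappa-\varphi$ is within a negligible distance of a mild function. Inverses and compositions of admissible maps are admissible. So is $f^n\colon V^0(y)\to V^0(f^ny)$ for logarithmic $n$.

If $y,y'$ are regular and $d(y,y')\le2h^a$, then $V^-(y)\cap V^+(y')$ is a disc of dimension $d_0$ on which both retractions are diffeomorphisms. By Proposition~\ref{pesin},
\[
\kappa_{y,y'}=\pi^+_{y'}\circ\bigl(\pi^-_y|V^-(y)\cap V^+(y')\bigr)^{-1}\colon V^0(y)\to V^0(y')
\]
is admissible and moves points by $O(h^{a\theta})$.

\begin{proposition}\label{centermild}
There is $x\in\Lambda$, depending on $h$, such that $\varphi$ is within a negligible distance of a mild function on a mild ball about $x$ in $V^0(x)$.
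\end{proposition}

\begin{proof}
We may assume $d_0\ge1$. Fix $A\ge1$. It suffices to show that every sequence $h\to0$ has a subsequence along which the conclusion holds with an error $h^{\alpha A/2}$. Indeed, each finite part of this statement then holds for all small $h$, and we can diagonalize.

\emph{Step 1: the directions in which $\varphi$ is regular.} For $x\in\Lambda'$, let $\g_x$ be the set of mild vector fields $V$, defined on a mild ball about $x$ in $V^0(x)$, for which there is a mild function $b$ with
\begin{equation}\label{weak}
\int\varphi\,V^t\omega\approx\int b\,\omega
\end{equation}
for all test functions $\omega$ of order $A$ supported in the ball. Here $V^t$ is the transpose of $V$. The set $\g_x$ is a module over the mild functions and is closed under brackets. Admissible maps preserve condition \eqref{weak}.

If $V\in\g_x$ and $h^{-\beta}V$ is mild, then $h^{-\beta}V\in\g_x$. To see this, test \eqref{weak} against mollifiers at scale $h^\eps$ with many vanishing moments. This gives $|b|\le h^{\beta-\eps-o(1)}$ on a smaller ball for every $\eps$, so $h^{-\beta}b$ is mild.

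Choose a subsequence, a point $x\in\Lambda'$ and fields $V_1,\dots,V_q\in\g_x$ with $|V_1\wedge\dots\wedge V_q|(x)\ge h^{o(1)}$, so that $q\ge0$ is as large as possible. If $q=d_0$, then the coordinate vector fields are in $\g_x$. The mollification of $\varphi$ at scale $h^A$ is then mild, and it is within $h^{\alpha A-o(1)}$ of $\varphi$. So we assume $q<d_0$ and look for a contradiction.

\emph{Step 2: every $V\in\g_x$ is a combination of the $V_i$ up to a field which is flat at $x$.} We may assume that $V$ is orthogonal to the $V_i$. Suppose it is not flat at $x$. Along a subsequence,
\[
\sup_{B(x,h^\eps)}|V|=h^{\beta(\eps)+o(1)},\qquad\beta(\eps)<\infty,
\]
for all rational $\eps>0$. Let $\beta=\inf\beta(\eps)=\lim_{\eps\to0}\beta(\eps)$. On a sufficiently small mild ball $W=h^{-\beta}V$ is mild, so $W\in\g_x$.

For $y\in\Lambda'\cap B(x,h^\eps)$, the $E^0(x)$ coordinates of $\kappa_{y,x}(y)$ and of $y$ differ by at most $h^{\eps(1+\theta/2)}$. By \eqref{thick}, the latter coordinates fill a fraction $h^{o(1)}$ of a ball of radius $Ch^\eps$. Apply the Remez inequality to a Taylor polynomial of $W$ of high degree. We find such a $y$ with
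\[
|W(\kappa_{y,x}(y))|\ge h^{\beta(\eps)-\beta+o(1)} .
\]
Let $\eps\to0$ slowly, and pull back $V_1,\dots,V_q,W$ by $\kappa_{y,x}$. We obtain $q+1$ fields in $\g_y$ which contradict the choice of $q$.

In particular Step 2 applies to the brackets $[V_i,V_j]$. The formal Frobenius theorem gives a mild function $I$ on $V^0(x)$ such that $|dI(x)|\ge h^{o(1)}$ and $VI$ is flat at $x$ for every $V\in\g_x$.

\emph{Step 3: invariance under small symmetries.} Call a mild function $I'$ near a regular point $y$ in $V^0(y)$ an \emph{integral at $y$} if it has the following property. Whenever $\kappa$ is an admissible map of $V^0(y)$ to itself, defined near $y$, which moves points by at most $h^{A'}$ for some $A'>A$, the function $I'\circ\kappa-I'$ is flat at $y$. We claim that $I$ is an integral at $x$.

Given $\kappa$, there is a vector field $V$, with $h^{-A'}V$ mild, whose time one map satisfies $e^V\approx\kappa$. It is found by iterating $V\mapsto V+(\kappa-e^V)$, which reduces the error by a factor $h^{A'-o(1)}$ at each step. On test functions of order $A$, each application of $V^t$ gains a factor $h^{A'-A-o(1)}$. Write $z/(e^z-1)=\sum c_jz^j$, and put $\omega'=\sum c_j(V^t)^j\omega$, truncating the sum at a slowly growing index. Then $(e^{V^t}-1)\omega'\approx V^t\omega$. Let $b_0$ be mild with $\varphi\circ\kappa-\varphi\approx b_0$. Since $\varphi$ is H\"older,
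\[
\int\varphi\,V^t\omega\approx\int(\varphi\circ e^V-\varphi)\,\omega'
\approx\int b_0\,\omega'=\int\Bigl(\sum c_jV^jb_0\Bigr)\omega .
\]
So $V\in\g_x$. Hence $VI$ is flat at $x$, and therefore so is $I\circ\kappa-I$.

By conjugation, integrals are carried to integrals by $f^n$, for logarithmic $n$, and by the maps $\kappa_{y,y'}$.

\emph{Step 4: extension to a neutral function.} Fix $a$ with $a\theta>A+1$ and put $\rho=h^a$. For $y\in\Lambda\cap B(x,\rho)$ let $I_y=I\circ\kappa_{y,x}$. Step 3, applied to $\kappa_{y',x}\circ\kappa_{y,y'}\circ\kappa_{y,x}^{-1}$, shows that the functions $I_y\circ\pi^\pm_y$ satisfy the hypothesis of Lemma~\ref{gluing}. So there is $P$ of order $a$ on $B(x,\rho)$ such that
\begin{equation}\label{extension}
P\approx I\ \text{ on }V^0(x),\qquad P(y)\approx I(\kappa_{y,x}(y))\ \text{ for }y\in\Lambda\cap B(x,\rho).
\end{equation}

Fix $y\in\Lambda\cap B(x,\rho/2)$ and a logarithmic $n$ of either sign. The same construction, applied to the integral $I_y\circ f^{-n}$ at $f^ny$ and to the set $f^n\Lambda$, gives a function $P_n$ on $B(f^ny,\rho)$. It has \emph{the same order} $a$. For $y'\in\Lambda\cap B(y,h^C)$, with $C$ large,
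\[
P(y')\approx I_y\bigl(\kappa_{y',y}(y')\bigr),\qquad
P_n(f^ny')\approx I_y\bigl(f^{-n}\circ\kappa_{f^ny',f^ny}\circ f^n(y')\bigr).
\]
The two admissible maps $V^0(y')\to V^0(y)$ which appear here are $h^{A+1}$-close if $C$ is large enough in terms of $|n|/\log(1/h)$. Since $I_y$ is an integral, $P_n\circ f^n\approx P$ on $\Lambda\cap B(y,h^C)$. By \eqref{thick} and Lemma~\ref{flat}(a), $P_n\circ f^n-P$ is flat at $y$. Hence
\[
|f^n_*j^k_yP|\le h^{-a(k+1)-1} .
\]
By \eqref{criterion}, $P$ is neutral on $\Lambda\cap B(x,\rho/2)$, so Proposition~\ref{noneutral} gives $dP(x)\approx0$. On the other hand $|dP(x)|\ge h^{o(1)}$ by \eqref{extension}. This is the contradiction we were looking for.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Let $x$ be as in Proposition~\ref{centermild}, fix $\eps>0$, and let $y\in\Lambda\cap B(x,h^\eps)$. Since $\kappa_{y,x}$ is admissible, $\varphi$ is within a negligible distance of a mild function on $V^0(y)$. By Proposition~\ref{pesin}(b) the same is true on $V^\pm(y)$. Lemma~\ref{gluing} gives $P$ of order $\eps$ on $B(x,h^\eps)$ with $P\approx\varphi$ on $\Lambda\cap B(x,h^\eps)$. This set has measure at least $h^{\eps d+o(1)}$. Let $\eps\to0$ slowly. Then $P$ is mild, so the graph of $\varphi$ over the resulting set is thin.
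\end{proof}

\section{Cohomology equations over accessible systems}

\subsection{Smoothness of the solutions}

\begin{theorem}\label{main}
Let $f$ be a $C^\infty$ partially hyperbolic diffeomorphism of a closed manifold $M$. Assume that $f$ is accessible and preserves a smooth volume.

If $\eta\in C^\infty(M)$ and $\varphi\in C^0(M)$ solves $\varphi\circ f-\varphi=\eta$, then $\varphi\in C^\infty(M)$.
\end{theorem}

We first prove regularity on most small balls, and then carry it along the leaves without loss.

\begin{lemma}\label{goodballs}
There is $a$ such that, for all $x$ outside a set of measure $h$, the function $\varphi$ is within a negligible distance of a function of order $a$ on $B(x,h^a)$.
\end{lemma}

\begin{proof}
We first show that the whole graph of $\varphi$ is thin. Let $S$ be given by Theorem~\ref{local}, fix $A$, and consider random paths with $y_0$ distributed according to $m|S$. Suppose that the graph is thin over a set $S_j$ which contains $y_j$ for all paths outside a set of measure $O(h^A)$. By (F3), the points of $S_j$ whose next plaque meets $S_j$ in measure less than $h^A$ have measure $O(h^A)$. By Proposition~\ref{saturation}, the graph is thin over the union $S_{j+1}$ of the plaques of the other points. We start with $S_0=S$ and continue up to $j=\ell$. By Lemma~\ref{paths}(b), $S_\ell$ is $h^N$-dense if $A$ is large. Since $\varphi$ is H\"older and $N$ is arbitrary, its graph is thin.

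Apply Lemma~\ref{graphs} to the graph, and work in one coordinate patch of $M$. Fix $N$, and replace each $u_i$ by a Taylor polynomial $p_i$ of bounded degree with $|p_i-u_i|\le h^{N+1}$ on $2B_i$. Consider the hypersurfaces $\{p_i-p_j=\pm h^N\}$, for the pairs such that $p_i-p_j$ is not constant. By the algebraic lemma, the $h^a$-neighborhood of each has measure $O(h^a)$. Take $a=20d+21$. Then, for $x$ outside a set of measure $h$, the closed ball $B$ of radius $h^a$ about $x$ meets neither $R$ nor any of these hypersurfaces.

The closed sets $\{y\in B:|\varphi(y)-p_i(y)|\le h^N/3\}$, for those $i$ such that $B_i$ meets $B$, cover $B$. If two of them intersect, then $|p_i-p_j|<h^N$ at one point of $B$, and hence on all of $B$. Since $B$ is connected, there is a single $i$ such that $|\varphi-p_i|=O(h^{N-10d-1})$ on $B$. Diagonalize in $N$.
\end{proof}

We say that $\varphi$ is \emph{mild at} $x$ if it is within a negligible distance of a mild function on a mild ball about $x$ in $M$. The next result propagates this property, which involves all the directions transverse to the leaf. For the propagation of regularity in the direction of the leaves see \cite{LefeuvreP26}.

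\begin{proposition}\label{propagation}
If $\varphi$ is mild at $x$, and $z$ lies in $W^s_{1/2}(x)$ or in $W^u_{1/2}(x)$, then $\varphi$ is mild at $z$.
\end{proposition}

\begin{proof}
We treat the stable case. Let $u\approx\varphi$ be mild near $x$.

\emph{Step 1: a moderate approximation along one leaf.} Apply Lemma~\ref{goodballs} with $h^{d+1}$ in place of $h$, and let $a$ be the resulting order. Let $n$ be the least integer with $\lambda^{n/2}\le h^{2a}$, so that $h^{-o(1)}$ and $e^{o(n)}$ mean the same thing. Since $m$ is invariant, there are $y\in B(x,h)$ and a function $v$ of order $a$ with $v\approx\varphi$ on $B(f^ny,h^a)$. For $0\le j\le n/2$ put
\[
W_j=W^s_1(f^jy),\qquad v_j=v\circ f^{n-j}-\sum_{0\le i<n-j}\eta\circ f^i .
\]
Then $v_j$ is moderate, and $v_j\approx\varphi$, on an $h^C$-neighborhood of $W_j$. By (F1) and Lemma~\ref{jets},
\begin{equation}\label{apriori}
\text{every derivative of $j^kv_j$ along $W_j$ is at most }e^{C(k+1)n},
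\end{equation}
where $C$ does not depend on $k$ or on the order of the derivative. Moreover $v_0-u$ is flat at $y$. Therefore
\begin{equation}\label{atcenter}
|j^kv_j(f^jy)|\le L^{kj}e^{o(n)} .
\end{equation}

\emph{Step 2: improving the bounds.} For $0<t\le1/2$ let $j(t)=\lfloor tn\rfloor$. Let $b(t)$ be the infimum of the numbers $b>0$ such that, for every $k$,
\begin{equation}\label{growth}
\sup_{W_{j(t)}}|j^kv_{j(t)}|\le e^{b(k+1)n+o(n)} .
\end{equation}
It is finite by \eqref{apriori}. If $b>b(t)$, interpolation with \eqref{apriori} shows that all derivatives of $j^kv_{j(t)}$ along the leaf satisfy the bound \eqref{growth} as well.

The image of $W_{j(t/2)}$ in $W_{j(t)}$ has radius $O(\lambda^{tn/2})$. On this image, Taylor's formula with a remainder of order $D$, together with \eqref{atcenter}, gives
\[
|j^kv_{j(t)}|\le e^{o(n)}\bigl(L^{(k+D)tn}+\lambda^{Dtn/2}e^{b(k+1)n}\bigr).
\]
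Take $D=\lceil b(k+1)/(2t\log L)\rceil$. Returning to $W_{j(t/2)}$ costs a factor at most $L^{ktn}e^{o(n)}$. We obtain
\[
b(t/2)\le(1-\vartheta)\,b(t)+2t\log L,\qquad
\vartheta=\frac{\log(1/\lambda)}{4\log L} .
\]
Hence $b(2^{-i})\to0$ as $i\to\infty$.

\emph{Step 3: the neighboring leaves.} Fix a small $\eps>0$. Choose $t=2^{-i}$ and $b>b(t)$, both very small in terms of $\eps$, and put $j=j(t)$. Take uniformly smooth coordinates $(s,\zeta)$ in which $W_j=\{\zeta=0\}$. Let $w_j$ be the Taylor polynomial of $v_j$ in $\zeta$, of slowly growing degree. By Step 2,
\begin{equation}\label{anisotropic}
|\partial_s^\mu\partial_\zeta^\nu w_j|\le e^{b(|\nu|+1)n+o(n)}\qquad\text{for }|\zeta|\le e^{-2bn} .
\end{equation}
The function $w=w_j\circ f^j-\sum_{0\le l<j}\eta\circ f^l$ has the same jets as $v_0$ along $W_0$. It has order $O(b+t)$ near each point of $W_0$, and we may assume that this order is less than $\theta\eps/2$. Since $w-u$ is flat at $y$, we get $w\approx\varphi$ on $B(y,h^{\theta\eps/2})$.

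Let $z'\in B(z,h^\eps)$. By (F2) there is $y'\in W^s_{3/4}(z')$ with $d(y,y')\le2h^{\theta\eps}$. As $t$ is small, $d(f^jy,f^jy')\le h^{\theta\eps/2}$. By (F2) and interpolation, $W^s_{1/2}(f^jy')$ is the graph of a function $\zeta(s)$ which, with all its derivatives, is at most $h^{\theta^2\eps/3}\le e^{-2bn}$. So \eqref{anisotropic} shows that $e^{-bn}(\varphi-w_j)$ is mild on this plaque. It is negligible on a ball of radius $h^C$ about $f^jy'$. By Lemma~\ref{smallness} it is negligible on the ball of radius $\lambda^j$, which contains $f^jz'$. Therefore $\varphi(z')\approx w(z')$.

We have shown that $\varphi$ is within a negligible distance of a function of order $\eps$ on $B(z,h^\eps)$. Let $\eps\to0$ slowly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{goodballs} with $h^\eps$ in place of $h$, and let $\eps\to0$ slowly. This gives a point, depending on $h$, at which $\varphi$ is mild. By accessibility and $\ell$ applications of Proposition~\ref{propagation}, $\varphi$ is mild at every point, however that point depends on $h$. So the bounds are uniform over $M$.

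Fix $k$. A partition of unity gives functions $\varphi_h$ on $M$ with $\|\varphi_h\|_{C^{2k}}\le h^{-1}$ and $\|\varphi-\varphi_h\|_{C^0}\le h^3$. By interpolation, $\|\varphi_h-\varphi_{h/2}\|_{C^k}=O(h)$. Hence $\varphi_{2^{-i}}$ converges to $\varphi$ in $C^k$.
\end{proof}

\subsection{Dependence on parameters}

For a closed path made of stable and unstable legs, the sum over the legs of the right hand sides of \eqref{leaves} and of its unstable analogue is, up to sign, the \emph{periodic cycle functional} of \cite{KatokK96}.

\begin{theorem}\label{parameters}
Let $f$ be as in Theorem~\ref{main}, and fix $p\in M$.

\textup{(a)} For $\eta\in C^\infty(M)$, equation \eqref{cohomology} has a $C^\infty$ solution if and only if $\int\eta\,dm=0$ and all the periodic cycle functionals of $\eta$ vanish. These $\eta$ form a closed subspace of $C^\infty(M)$. For every $k$ there are $K$ and $C$ such that the solution with $\varphi(p)=0$ satisfies $\|\varphi\|_{C^k}\le C\|\eta\|_{C^K}$.

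\textup{(b)} Let $U\subset\R^n$ be open and $0\le r\le\infty$. Suppose that $u\mapsto\eta^u$ is in $C^r(U,C^\infty(M))$, that each $\varphi^u$ is a continuous solution with data $\eta^u$, and that $u\mapsto\varphi^u(p)$ is $C^r$. Then $u\mapsto\varphi^u$ is in $C^r(U,C^\infty(M))$.
\end{theorem}

\begin{proof}
By \cite[Theorem~A, I]{Wilkinson13}, the periodic cycle functionals vanish exactly when $\eta$ differs by a constant from a function of the form $\varphi\circ f-\varphi$ with $\varphi$ continuous. The constant is the mean of $\eta$. With Theorem~\ref{main} this gives the characterization in (a), and the conditions are closed.

A continuous invariant function is constant, by accessibility. So $\varphi\mapsto\varphi\circ f-\varphi$ is a continuous bijection from $\{\varphi\in C^\infty(M):\varphi(p)=0\}$ onto a closed subspace of $C^\infty(M)$. Its inverse $\mathcal S$ is continuous by the open mapping theorem. This proves (a), and (b) follows from $\varphi^u=\mathcal S\eta^u+\varphi^u(p)$.
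\end{proof}

\begin{remark}
If $f$ is also center bunched, which is automatic when $\dim E^c=1$, then a measurable solution agrees almost everywhere with a continuous one \cite[Theorem~A, III]{Wilkinson13}. In this case Theorem~\ref{main} applies to measurable solutions as well.
\end{remark}

\begin{remark}
The proof uses the invariant volume in an essential way, and it uses infinitely many derivatives of $f$ and $\eta$. It gives no value for $K$ in Theorem~\ref{parameters}. We make no claim about dissipative systems, about data of finite regularity, or about equations with values in non-commutative groups.
\end{remark}

\end{document}
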